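\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Tr}{Tr}

\title[The Ionization Conjecture for Molecules]{The Ionization Conjecture for Molecules in Hartree--Fock, Kohn--Sham and M\"uller Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
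Solovej proved the ionization conjecture for atoms in Hartree--Fock theory. We prove it for molecules: \(K\) nuclei of total charge \(Z\) bind at most \(Z+CK\) electrons, where \(C\) does not depend on \(K\), on the charges, or on the positions. The same bound holds in ensemble Kohn--Sham theory with local density or hybrid functionals, and for the M\"uller and power functionals. In Hartree--Fock theory minimality is not needed: every solution of Morse index \(k\) satisfies \(N\le Z+CK(1+k)^{1/3}\). We also bound the mean-field potential and the Hartree--Fock ionization energy, uniformly in the number of nuclei. The proof makes no comparison with Thomas--Fermi theory. It combines a maximum principle for the mean-field potential with an exterior \(L^1\)-estimate obtained from an embedding into \(\ell^1\).
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Negative ions carry very little charge. No isolated atom is known to hold more than one extra electron, however heavy its nucleus. The ionization problem is to derive a bound of this kind from quantum mechanics, and from the approximate theories in which molecules are actually computed.

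\medskip
\paragraph{Ionization conjecture.} If \(K\) nuclei of total charge \(Z\) bind \(N\) electrons, then \(N\le Z+CK\), with \(C\) independent of \(K\), of the charges and of the positions.
\medskip

For the many-body Schr\"odinger operator, Lieb~\cite{Lieb1984} obtained \(N<2Z+K\), by an argument that also applies in Hartree--Fock theory. Asymptotic neutrality of atoms was proved in~\cite{LSST} and made quantitative in~\cite{FS,SSS}. A recent preprint of OpenAI~\cite{OpenAI} proves the conjecture for strictly bound Schr\"odinger molecules with nuclear charges at least one. Much less is known beyond ground states. Lenzmann and Lewin~\cite{LL} showed that an atom has no eigenvalue at all when \(N\ge4Z+1\), and the same is conjectured for \(N>Z+C\); see~\cite{Nam}.

Among the theories that involve only the density, the Thomas--Fermi--von Weizs\"acker (TFW) model was settled for all molecules by Benguria and Lieb~\cite{BL}. With the Dirac exchange term included (TFDW), atoms were treated by Frank, Nam, and Van Den Bosch~\cite{FNV}. For two nuclei, Chen and Y.~Wu~\cite{CW} proved \(N\le Z+CZ^{153/154}(1+\log Z)^{3/8}\) uniformly in the geometry; another version of their preprint announces the full molecular TFDW result. S.~Wu~\cite{Wu} proved \(N\le Z+C(K)\) in that model.

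Quantum chemistry, however, works mainly with orbitals. Solovej proved the conjecture for atoms in reduced Hartree--Fock theory~\cite{Solovej1991} and then in Hartree--Fock theory~\cite{Solovej2003}. His method was extended to atoms in M\"uller theory~\cite{FNVMuller} and to the power functionals~\cite{Kehle}. For molecules, Goto treated reduced Hartree--Fock theory with comparable charges and separated nuclei~\cite{Goto2020}. The preprint~\cite{Goto2021} states the bound \(N\le Z+CKR_{\min}^{-3}\) in Hartree--Fock and M\"uller theory, where \(R_{\min}\) is the least distance between nuclei. To our knowledge no bound on the excess charge that is uniform in the charges and positions was known in these theories, even for two nuclei. The Hartree--Fock bound \(N\le Z+C(K)\) is mentioned as an expected result in~\cite{Wu}. The many-body theorem does not imply it, because the variational problems are different.

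The first obstacle lies in the method of~\cite{Solovej2003}, which compares the state with a Thomas--Fermi atom at a sequence of growing radii. In a molecule the nuclei enter this iteration at different scales, and the constants come to depend on \(K\). The comparison is also one of energies, so it is tied to minimizers.

The second obstacle appears if one follows Benguria and Lieb instead. They bound the mean-field potential from below by applying the maximum principle to a combination of the potential and the density. This needs a differential equation for the density. In an orbital theory there is no such equation, and the Pauli principle is available only in integrated form.

The third obstacle is to count the electrons far from the nuclei. Local and M\"uller exchange let electrons bind to each other, which defeats Lieb's argument. The substitute is to cut the state by half-spaces~\cite{FKN,FNV}. In the molecular versions of this device~\cite{CW,Wu} the region nearest to each nucleus is counted separately, and a bound linear in \(K\) does not result.

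In this paper we overcome these obstacles and prove \(N\le Z+CK\) for a family of functionals containing all the orbital theories above, as well as Kohn--Sham theory in the local density approximation. For the Hartree--Fock equations we also treat local minimizers and excited states. For these we know of no earlier bound on \(N-Z\) independent of \(Z\), even for atoms. There are three steps. We first show that the mean-field potential is bounded below by a universal constant. Here a local regularity lemma and a tunnelling estimate produce a superharmonic function, which replaces the one in~\cite{BL}. Next we bound the potential from above, by inserting electrons into a single ball. Finally we cut the state by half-spaces in \(\ell^1\), after a map built from the inversions at all the nuclei. The argument is self-contained apart from standard inequalities. We do not estimate \(C\), and we do not treat gradient-corrected functionals.

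Section~\ref{sec:results} contains the statements and the notation. Section~\ref{sec:variation} derives two inequalities, for removing and for inserting electrons. The lower bound on the potential is proved in Section~\ref{sec:lower}, and the upper bound in Section~\ref{sec:upper}. Section~\ref{sec:exterior} gives the exterior estimates, and Section~\ref{sec:proofs} concludes the proofs.

\section{Main Results and Notation}\label{sec:results}

\subsection{The functionals and the main results}

Fix the number \(q\ge1\) of spin states, parameters \(\theta\in[0,1]\), \(p\in[1/2,1]\), \(\Lambda\ge1\), and a function \(e\in C^1([0,\infty))\) with
\begin{equation}\label{eq:e}
e(0)=0,\qquad -\Lambda(1+t^{1/3})\le e'(t)\le0 .
\end{equation}
The letters \(C,c\) denote positive constants that depend only on \(q\) and \(\Lambda\). The nuclei have arbitrary positions \(R_1,\dots,R_K\in\R^3\) and arbitrary real charges \(Z_1,\dots,Z_K>0\). We put
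\[
Z=\sum_{j=1}^KZ_j,\qquad V(x)=\sum_{j=1}^K\frac{Z_j}{|x-R_j|}.
\]
Let \(\mathcal P\) be the set of operators \(\gamma\) on \(L^2(\R^3;\mathbb C^q)\) with \(0\le\gamma\le1\) and \(\Tr(1-\Delta)\gamma<\infty\), and let \(\rho_\gamma\) be the spin-summed density of \(\gamma\). Integral kernels are \(q\times q\) matrices, and \(|A(x,y)|\) is the Hilbert--Schmidt norm of the matrix. The direct and exchange energies are
\[
\mathcal D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy,\qquad
X(A)=\frac12\iint\frac{|A(x,y)|^2}{|x-y|}\,dx\,dy .
\]

\begin{definition}[Energy functional]
For \(\gamma\in\mathcal P\) and real \(N\ge0\), let
\begin{gather*}
\E_V(\gamma)=\Tr(-\Delta-V)\gamma+\mathcal D(\rho_\gamma)+\int e(\rho_\gamma)\,dx-\theta X(\gamma^p),\\
E_V(N)=\inf\{\E_V(\gamma):\gamma\in\mathcal P,\ \Tr\gamma=N\}.
\end{gather*}
\end{definition}

Every term is finite, by Lemma~\ref{lem:xc} below and Hardy's inequality. The family contains the following theories.
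\begin{itemize}
\item Hartree--Fock: \(e=0\), \(\theta=p=1\). Reduced Hartree--Fock: \(e=0\), \(\theta=0\).
\item Ensemble (or extended) Kohn--Sham theory in the local density approximation: \(\theta=0\), for instance with \(e(t)=-c_{\mathrm D}t^{4/3}\). Its hybrids with exact exchange have \(0<\theta<1\) and \(p=1\).
\item M\"uller: \(e=0\), \(\theta=1\), \(p=1/2\). The power functionals have \(1/2<p<1\).
\end{itemize}
For the existence of minimizers for neutral and positive molecules, see~\cite{LS,Solovej1991,AC,FLSS}.

\begin{theorem}[Ionization bound]\label{thm:main}
There is a constant \(C\), depending only on \(q\) and \(\Lambda\), with the following property. For all \(K\ge1\), all nuclear positions and charges, and all \(N>0\), if \(E_V(N)\) has a minimizer, then
\[
N\le Z+CK .
\]
\end{theorem}

The linear growth in \(K\) cannot be improved. Take \(K\) nuclei of charge \(1/2\) in Hartree--Fock theory and let their distances tend to infinity. The lowest eigenvalue of \(-\Delta-V\) tends to \(-1/16\), and so \(E_V(n)\to-n/16\) for \(n=0,\dots,K\). Eventually \(E_V(K)<E_V(n)\) for all these \(n<K\). This implies that \(E_V(K)\) has a minimizer~\cite{Lewin}, and its excess charge is \(K/2\).

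\begin{definition}[Hartree--Fock solutions]
A \emph{Hartree--Fock solution} is a projection \(\gamma=\sum_{i=1}^N|u_i\rangle\langle u_i|\), with \(N\ge1\) and orthonormal \(u_i\in H^1\), such that
\[
H_\gamma u_i=\mu_iu_i,\qquad \mu_1\le\dots\le\mu_N,\qquad
H_\gamma=-\Delta-V+\rho_\gamma*|\cdot|^{-1}-\mathcal X_\gamma .
\]
Here \(\mathcal X_\gamma\ge0\) is the operator with kernel \(\gamma(x,y)/|x-y|\). The \emph{number of holes} of \(\gamma\) is the rank of the projection \((1-\gamma)\mathbf 1(H_\gamma<\mu_N)\).
\end{definition}

The solutions without holes are those obeying the Aufbau principle, that is, the fixed points of the self-consistent field iteration.

\begin{theorem}[Excited states]\label{thm:hf}
Every Hartree--Fock solution with \(k<\infty\) holes satisfies
\[
N\le Z+CK(1+k)^{1/3}.
\]
The number of holes is at most the Morse index of \(\gamma\) as a critical point of \(\E_V\) on projections of rank \(N\). In particular, \(N\le Z+CK\) for every local minimizer and for every solution obeying the Aufbau principle.
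\end{theorem}

Write \(\delta(x)=\min_j|x-R_j|\) for the distance to the nuclei.

\begin{theorem}[Screening, size and ionization energy]\label{thm:size}
Let \(\gamma\) be a minimizer of \(E_V(N)\), or a Hartree--Fock solution without holes. If \(N\ge Z\), then
\begin{gather}
-C\le V(x)-\rho_\gamma*|\cdot|^{-1}(x)\le C\bigl(1+\delta(x)^{-4}\bigr)\qquad(\delta(x)>0),\label{eq:thm-pot}\\
\int_{\{\delta>r\}}\rho_\gamma\,dx\le CKr^{-3}\qquad(0<r\le1).\label{eq:thm-size}
\end{gather}
In Hartree--Fock theory, for every integer \(N\ge1\) for which \(E_V(N)\) has a minimizer,
\begin{equation}\label{eq:thm-ion}
E_V(N-1)-E_V(N)\le C\bigl(1+(Z-N)_+\bigr)^2 .
\end{equation}
\end{theorem}

The right sides of \eqref{eq:thm-pot} and \eqref{eq:thm-ion} do not involve \(K\). The case \(N=K=1\) shows that the exponent in \eqref{eq:thm-ion} is optimal.

\subsection{Notation}\mbox{}

\paragraph{States and potentials.}
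A \emph{state} is either a minimizer of \(E_V(N)\) with \(N>0\), in which case we put \(k=0\), or a Hartree--Fock solution with \(k<\infty\) holes. From now on \(\gamma\) is a state, and
\[
\rho=\rho_\gamma,\qquad \Phi=V-\rho*|\cdot|^{-1},\qquad
\Phi_r=V-(\rho\mathbf 1_{\{\delta\le r\}})*|\cdot|^{-1},\qquad m_r=\int_{\{\delta>r\}}\rho .
\]
We write \(\rho(B)=\int_B\rho\). Let \(\nu\) be the measure with mass \(Z_j\) at \(R_j\), so that \(-\Delta\Phi=4\pi(\nu-\rho)\). Since \(\rho\in L^1\cap L^{5/3}\), the function \(\rho*|\cdot|^{-1}\) is continuous and vanishes at infinity. We may therefore define
\[
h=-\inf\Phi\in[0,\infty),\qquad v=\Phi+h .
\]
Then \(v\ge0\), \(\inf v=0\), and \(v\to h\) at infinity.

\paragraph{Molecular geometry.}
Away from the nuclei let
\[
W(x)=\sum_{j=1}^K\frac1{|x-R_j|},\qquad w_j(x)=\frac1{W(x)|x-R_j|}.
\]
These satisfy \(\sum_jw_j=1\), \(1/W\le\delta\), and \(|\nabla W|\le W^2\).

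\paragraph{Cutoffs.}
A \emph{cutoff} is a bounded nonnegative Lipschitz function on \(\R^3\). A \emph{partition} is a pair of cutoffs with \(f^2+g^2=1\). For a cutoff \(\chi\) we put \(T(\chi)=\Tr(-\Delta)\chi\gamma\chi\).

\section{Removing and Inserting Electrons}\label{sec:variation}

This section extracts two local inequalities from the definition of a state. Sections~\ref{sec:lower} and~\ref{sec:upper} use the energy functional only through them.

\subsection{Kinetic and exchange energy}

Write \(\gamma=\sum_in_i|u_i\rangle\langle u_i|\) and \(\tau=\sum_in_i|\nabla u_i|^2\). Then
\begin{equation}\label{eq:T}
T(\chi)=\int\bigl(\chi^2\tau+\chi\nabla\chi\cdot\nabla\rho+|\nabla\chi|^2\rho\bigr).
\end{equation}
The Hoffmann-Ostenhof inequality \(|\nabla\sqrt\rho|^2\le\tau\) gives \(T(\chi)\ge\int|\nabla(\chi\sqrt\rho)|^2\). It also shows that each of \(T(\chi)\) and \(\int\chi^2\tau\) is at most twice the other plus \(2\int|\nabla\chi|^2\rho\). For a partition, \eqref{eq:T} yields the IMS formula
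\begin{equation}\label{eq:IMS}
T(f)+T(g)=T(1)+\int(|\nabla f|^2+|\nabla g|^2)\rho .
\end{equation}
We use the Lieb--Thirring inequality~\cite{LT} in the form \(\int(\chi^2\rho)^{5/3}\le CT(\chi)\) for \(0\le\chi\le1\), and the hydrogen bound
\begin{equation}\label{eq:hydrogen}
|\cdot-y|^{-1}\le-\alpha\Delta+(4\alpha)^{-1}\qquad(\alpha>0,\ y\in\R^3).
\end{equation}

Let \(X(A,B)\) be the symmetric bilinear form associated with \(X\) on self-adjoint Hilbert--Schmidt operators of finite exchange energy. The kernel \(|x-y|^{-1}\) is a positive superposition of products \(\mathbf 1_S(x)\mathbf 1_S(y)\) over balls \(S\)~\cite{FdlL}, and \(\Tr(\mathbf 1_SA\mathbf 1_SB)\ge0\) for \(A,B\ge0\). Hence
\begin{equation}\label{eq:Xpos}
X(A,B)\ge0\ \text{ if }A,B\ge0,\qquad X(A)\ge X(B)\ \text{ if }A\ge B\ge0 .
\end{equation}
The function \(t\mapsto t^p\) is operator monotone and operator concave. Moreover, Hansen's inequality~\cite{Hansen} gives
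\begin{equation}\label{eq:Hansen}
(fAf)^p\ge fA^pf\qquad(A\ge0,\ 0\le f\le1).
\end{equation}
Our handling of the exchange term through \eqref{eq:hydrogen}--\eqref{eq:Hansen} follows~\cite{FLSS,FNVMuller,Kehle}.

\begin{lemma}\label{lem:xc}
There is \(b=b(q,\Lambda)>0\) such that, for every \(\gamma\in\mathcal P\) and every cutoff \(\chi\),
\begin{equation}\label{eq:wLT}
\int\chi^2\rho^{5/3}\le CT(\chi)+C\int|\nabla\chi|^2\rho
\end{equation}
and
\begin{equation}\label{eq:xc}
\begin{split}
\Lambda\int\chi^2(\rho+\rho^{4/3})+{}&\iint\frac{\chi(x)^2|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy\\
&\le\frac12T(\chi)+\int|\nabla\chi|^2\rho+b\int\chi^2\rho .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For \(t>0\), the Lieb--Thirring inequality with the cutoff \(\min\{1,(2\chi/t-1)_+\}\) gives
\[
\int_{\{\chi\ge t\}}\rho^{5/3}\le C\int_{\{\chi>t/2\}}\tau+Ct^{-2}\int_{\{t/2<\chi<t\}}|\nabla\chi|^2\rho .
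\]
Integration against \(2t\,dt\) proves \eqref{eq:wLT}.

Apply \eqref{eq:hydrogen} with \(\alpha=1/4\) to \(x\mapsto\chi(x)\gamma^p(x,y)\) and integrate in \(y\). Since \(\gamma^{2p}\le\gamma\), the double integral in \eqref{eq:xc} is at most \(\frac14T(\chi)+\int\chi^2\rho\). For the first term, use \(\rho^{4/3}\le\alpha\rho^{5/3}+\rho/(4\alpha)\) with small \(\alpha\), and then \eqref{eq:wLT}.
\end{proof}

\subsection{The two inequalities}

\begin{proposition}\label{prop:RI}
For every state there are a number \(\mu\le0\) and an orthogonal projection \(\Pi\) of rank \(k\) with the following properties. For every cutoff \(\chi\),
\begin{equation}\label{eq:R}
\frac12T(\chi)\le\int(\Phi+\mu+b)\chi^2\rho+2\int|\nabla\chi|^2\rho .
\end{equation}
For every partition \(f,g\) and every \(\omega\in\mathcal P\) with \(\omega\le g^2\) and \(\omega\Pi=0\),
\begin{equation}\label{eq:I}
\Tr(-\Delta-\Phi-\mu)\omega\ge-\int(\Phi+\mu+2b)g^2\rho-3\int(|\nabla f|^2+|\nabla g|^2)\rho .
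\end{equation}
For a Hartree--Fock solution one can take \(\mu=\mu_N\).
\end{proposition}

\begin{proof}
\emph{Minimizers.} Here \(\Pi=0\). For \(\gamma'\in\mathcal P\) set
\[
\mathcal L(\gamma')=\Tr(-\Delta-\Phi+e'(\rho))\gamma'-2\theta X(\gamma^p,(\gamma')^p).
\]
By \eqref{eq:Xpos} and operator concavity, \(\mathcal L\) is convex. For the same reasons \(\gamma_t=(1-t)\gamma+t\gamma'\) satisfies
\[
X(\gamma_t^p)\ge X\bigl((1-t)\gamma^p+t(\gamma')^p\bigr)\ge X(\gamma^p)+2tX\bigl(\gamma^p,(\gamma')^p-\gamma^p\bigr).
\]
The other terms of \(\E_V(\gamma_t)\) are differentiable at \(t=0\), by \eqref{eq:e} and dominated convergence. Thus
\[
\limsup_{t\downarrow0}t^{-1}\bigl(\E_V(\gamma_t)-\E_V(\gamma)\bigr)\le\mathcal L(\gamma')-\mathcal L(\gamma),
\]
and \(\gamma\) minimizes \(\mathcal L\) at trace \(N\).

The function \(l(n)=\inf\{\mathcal L(\gamma'):\Tr\gamma'=n\}\) is convex on \([0,\infty)\) and finite at \(N\). Dilating a trial operator shows that \(l\le0\). So \(l\) has a subgradient \(\mu\) at \(N\), and \(\mu\le0\). In other words,
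\[
\mathcal L(\gamma')-\mathcal L(\gamma)\ge\mu(\Tr\gamma'-N)\qquad\text{for all }\gamma'\in\mathcal P .
\]
Take \(\gamma'=f\gamma f+\omega\), with a cutoff \(f\le1\) and \(\omega\in\mathcal P\), \(\omega\le1-f^2\). Then \((\gamma')^p\ge f\gamma^pf\) by \eqref{eq:Hansen}. As \(e'\le0\) and \(\theta\le1\), we get
\begin{equation}\label{eq:EL}
\begin{split}
\Tr(-\Delta-\Phi-\mu)\omega\ge{}&T(1)-T(f)-\int(1-f^2)\bigl(\Phi+\mu-e'(\rho)\bigr)\rho\\
&-\iint\bigl(1-f(x)f(y)\bigr)\frac{|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy .
\end{split}
\end{equation}
Choose \(\omega=0\) and \(f=1-t\chi^2\), divide by \(2t\), and let \(t\downarrow0\). By \eqref{eq:T},
\[
T(\chi)-\int|\nabla\chi|^2\rho\le\int\bigl(\Phi+\mu-e'(\rho)\bigr)\chi^2\rho+\iint\frac{\chi(x)^2|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy .
\]
Together with \eqref{eq:xc} this is \eqref{eq:R}. For a partition we have \(1-f(x)f(y)\le g(x)^2+g(y)^2\). So \eqref{eq:I} follows from \eqref{eq:EL}, \eqref{eq:IMS}, and twice \eqref{eq:xc} with \(\chi=g\).

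\emph{Hartree--Fock solutions.} Let \(\mu=\mu_N\) and \(\Pi=(1-\gamma)\mathbf 1(H_\gamma<\mu)\). We have \(H_\gamma\le-\Delta+\rho*|\cdot|^{-1}\), and the last potential vanishes at infinity. If \(\mu\) were positive, \(\Pi\) would therefore have infinite rank. Hence \(\mu\le0\). Testing the equations with \(\chi^2u_i\) gives
\begin{equation}\label{eq:HFid}
\begin{split}
\sum_{i=1}^N(\mu_i-\mu)\|\chi u_i\|_2^2={}&T(\chi)-\int|\nabla\chi|^2\rho-\int(\Phi+\mu)\chi^2\rho\\
&-\iint\frac{\chi(x)^2|\gamma(x,y)|^2}{|x-y|}\,dx\,dy .
\end{split}
\end{equation}
The left side is nonpositive, so \eqref{eq:xc} gives \eqref{eq:R}. Next, \(H_\gamma\) commutes with \(\gamma\) and \(\Pi\), and \(H_\gamma\ge\mu\) on the range of \(1-\gamma-\Pi\). For \(\omega\) as in \eqref{eq:I} it follows that
\[
\Tr(-\Delta-\Phi-\mu)\omega\ge\Tr(H_\gamma-\mu)\omega\ge\sum_i(\mu_i-\mu)\langle u_i,\omega u_i\rangle\ge\sum_i(\mu_i-\mu)\|gu_i\|_2^2 .
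\]
Now \eqref{eq:HFid} and \eqref{eq:xc} with \(\chi=g\) give \eqref{eq:I}.
\end{proof}

\section{A Lower Bound on the Mean-Field Potential}\label{sec:lower}

The following theorem is the central step. It uses only the removal inequality \eqref{eq:R}, so its constants do not depend on \(k\).

\begin{theorem}\label{thm:lower}
Every state satisfies \(\Phi\ge-C\) and \(|\mu|\le C(1+(Z-N)_+)^2\).
\end{theorem}

Put \(M=h+|\mu|-b\). If \(M<0\) the theorem is trivial, so we assume \(M\ge0\) throughout this section. Inequality \eqref{eq:R} becomes
\begin{equation}\label{eq:RM}
\frac12T(\chi)+M\int\chi^2\rho\le\int v\chi^2\rho+2\int|\nabla\chi|^2\rho .
\end{equation}
When \(M\) is large, the region where \(v\) is small is classically forbidden. We shall see that it holds too few electrons for \(v\) to have a minimum there.

\subsection{Local estimates}

For \(s>0\) define
\[
\zeta_s(y)=(1-|y|^2/s^2)_+,\qquad\eta_s=\frac{15}{8\pi s^3}\,\zeta_s,\qquad v_s=v*\eta_s .
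\]
Then \(\int\eta_s=1\), and Newton's theorem gives
\begin{equation}\label{eq:kappa}
\kappa_s(y):=\frac1{|y|}-\eta_s*|\cdot|^{-1}(y)=\frac{15}8\int_{1/s}^\infty(1-u^2|y|^2)_+^2\,du .
\end{equation}
In particular,
\begin{equation}\label{eq:mean}
v=v_s+(\nu-\rho)*\kappa_s,\qquad0\le\kappa_s(y)\le|y|^{-1}\mathbf 1_{\{|y|<s\}} .
\end{equation}
We also have
\begin{equation}\label{eq:kappadiff}
0\le\kappa_t-\kappa_s\le Cs^{-1}\zeta_t^3\qquad(s\le t).
\end{equation}
For \(|y|\le t/2\) this is clear from \eqref{eq:kappa}. For \(t/2<|y|<t\), the integrand defining \(\kappa_t\) is at most \(\zeta_t(y)^2\), and it is supported on an interval of length \(1/|y|-1/t\le2\zeta_t(y)/t\).

We measure the local size of \(v\) by
\[
a(x,t)=t^{-3}\int_{B(x,4t)}v+t^{-1}\nu(B(x,4t)).
\]

\begin{lemma}\label{lem:local}
For all \(x\in\R^3\) and \(t>0\),
\begin{gather}
v(y)\le Ca(x,t)+\int_{B(x,4t)}\frac{d\nu(z)}{|y-z|}\qquad(y\in B(x,2t)),\label{eq:vpoint}\\
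\rho(B(x,t))\le t\int_{B(x,t)}\frac{\rho(y)}{|x-y|}\,dy\le C+Ct^3a(x,t)^{3/2}.\label{eq:localmass}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:mean} with \(s=2t\), because \(v\ge0\). By Minkowski's inequality it implies \(\int_{B(x,2t)}v^{5/2}\le Ct^3a(x,t)^{5/2}\). Let \(\beta(y)=\min\{1,(2-|y-x|/t)_+\}\). From \eqref{eq:wLT} and \eqref{eq:RM} with \(\chi=\beta^{5/2}\),
\[
\int\beta^5\rho^{5/3}\le C\int\beta^5v\rho+Ct^{-2}\int\beta^3\rho .
\]
By Young's inequality the powers of \(\rho\) on the right can be absorbed. This leaves
\[
\int_{B(x,t)}\rho^{5/3}\le Ct^3a(x,t)^{5/2}+Ct^{-2}.
\]
The \(L^{5/2}(B(x,t))\) norm of \(|x-\cdot|^{-1}\) is \(Ct^{1/5}\), so H\"older's inequality gives \eqref{eq:localmass}.
\end{proof}

The next lemma passes from smallness of \(v\) on one ball to control of all charges on a larger ball.

\begin{lemma}\label{lem:reg}
There is \(\varepsilon=\varepsilon(q,\Lambda)\in(0,1)\) such that, if \(0<s\le\varepsilon^{1/2}\) and \(v_s(x)\le\varepsilon s^{-4}\), then
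\begin{equation}\label{eq:reg}
a(x,2s)\le C\varepsilon s^{-4},\qquad\int_{B(x,8s)}\frac{\rho(y)}{|x-y|}\,dy\le\frac\varepsilon2s^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
We take \(x=0\). The constants in this proof do not depend on \(\varepsilon\). For \(t>0\) put
\[
P(t)=t^4v_t(0)=\frac{15t}{8\pi}\int\zeta_tv,\qquad Y(t)=t^3\int\zeta_t^3\rho,\qquad S(t)=t^3\int\zeta_t^3\,d\nu .
\]
We first derive three inequalities between these quantities.

The function \(d(y)=t\zeta_t(y)/16\) is \(1/8\)-Lipschitz. Choose a maximal disjoint family of balls \(B(y_i,t_i/3)\) with \(y_i\in B(0,t)\) and \(t_i=d(y_i)\). The balls \(B(y_i,t_i)\) then cover \(B(0,t)\). On \(B(y_i,4t_i)\) we have \(t_i/2\le d\le3t_i/2\), so these larger balls have bounded overlap. Consequently
\[
\sum_it_i^3\le Ct^3,\qquad\sum_it_i^4a(y_i,t_i)\le C\bigl(P(t)+S(t)\bigr).
\]
Since \(Y(t)\le C\sum_it_i^3\rho(B(y_i,t_i))\), the bound \eqref{eq:localmass} gives
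\begin{equation}\label{eq:Y}
Y(t)\le Ct^3+C\sum_i\bigl(t_i^4a(y_i,t_i)\bigr)^{3/2}\le Ct^3+C\bigl(P(t)+S(t)\bigr)^{3/2}.
\end{equation}
Next test \(-\Delta v=4\pi(\nu-\rho)\) with \(\zeta_t^3\in C_c^2\). As \(|\Delta\zeta_t^3|\le Ct^{-2}\zeta_t\), we find
\begin{equation}\label{eq:S}
S(t)\le Y(t)+CP(t).
\end{equation}
Finally,
\begin{equation}\label{eq:P}
P(t)\le C\varepsilon+CY(t)\qquad(0<t\le16s).
\end{equation}
For \(t\le s\) this holds because \(v\ge0\), so that \(P\) is nondecreasing. For \(s\le t\le16s\) it follows from \(v_t-v_s=(\rho-\nu)*(\kappa_t-\kappa_s)\) and \eqref{eq:kappadiff}.

Combining \eqref{eq:Y}--\eqref{eq:P} with \(s^3\le\varepsilon^{3/2}\), we obtain
\[
Y(t)\le C_1\bigl(\varepsilon^{3/2}+Y(t)^{3/2}\bigr)\qquad(0<t\le16s).
\]
If \((2C_1)^{3/2}\varepsilon^{3/4}<1\), this excludes the value \(Y(t)=2C_1\varepsilon^{3/2}\). But \(Y\) is continuous and \(Y(0+)=0\). Hence \(Y(16s)\le2C_1\varepsilon^{3/2}\), and then \(P(16s)+S(16s)\le C\varepsilon\). Since \(\zeta_{16s}\ge3/4\) on \(B(0,8s)\), it follows that
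\[
a(0,2s)\le C\varepsilon s^{-4},\qquad\rho(B(0,8s))\le C\varepsilon^{3/2}s^{-3}.
\]
Use \eqref{eq:localmass} on \(B(0,2s)\), and the last mass bound on the rest of \(B(0,8s)\). This shows that the integral in \eqref{eq:reg} is at most \(C\varepsilon^{3/2}s^{-4}\), which suffices for small \(\varepsilon\).
\end{proof}

From now on \(\varepsilon\) is fixed. We turn to the tunnelling estimate.

\begin{lemma}\label{lem:tunnel}
There is \(C_*=C_*(q,\Lambda)\) such that, if \(0<s\le\varepsilon^{1/2}\), \(v_s(x)\le\varepsilon s^{-4}\) and \(M\ge C_*s^{-6}\), then
\begin{equation}\label{eq:tunnel}
2\rho*\eta_s(x)\le\rho*\eta_{3s}(x),\qquad2\rho*\kappa_s(x)\le\rho*\kappa_{3s}(x).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:reg}, the charge \(Z'=\nu(B(x,8s))\) is at most \(Cs^{-3}\). For large \(C_*\), the first term in \eqref{eq:vpoint} with \(t=2s\) is at most \(M/4\). Jensen's inequality therefore gives
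\[
\int_{B(x,2s)}\Bigl(v-\frac M2\Bigr)_+^{3/2}\le\int_{\R^3}\Bigl(\frac{Z'}{|y|}-\frac M4\Bigr)_+^{3/2}dy=C(Z')^3M^{-3/2}\le CC_*^{-3/2}.
\]
Let \(\chi(y)=\min\{1,(2-|y-x|/s)_+\}\). For large \(C_*\), the H\"older and Sobolev inequalities yield \(\int(v-M/2)_+\chi^2\rho\le T(\chi)/4\). By \eqref{eq:RM},
\[
\frac14T(\chi)+\frac M2\int\chi^2\rho\le2s^{-2}\rho(B(x,2s)).
\]
Applying \eqref{eq:hydrogen} to \(\chi\sqrt\rho\) with \(\alpha=M^{-1/2}\), we get
\[
\int_{B(x,s)}\frac{\rho(y)}{|x-y|}\,dy\le8M^{-1/2}s^{-2}\rho(B(x,2s))\le8C_*^{-1/2}s^{-1}\rho(B(x,2s)).
\]
Both \(\kappa_s\) and \(s^2\eta_s\) are at most \(|y|^{-1}\mathbf 1_{\{|y|<s\}}\). Both \(\kappa_{3s}-\kappa_s\) and \(s^2\eta_{3s}\) are nonnegative, and at least \(c/s\) on \(B(0,2s)\). So \eqref{eq:tunnel} holds once \(C_*\) is large.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
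If \(M<C_*\varepsilon^{-3}\), then \(h+|\mu|\le C\) and we are done. Otherwise define \(s\le\varepsilon^{1/2}\) by \(M=C_*s^{-6}\). It suffices to prove
\begin{equation}\label{eq:goal}
h=0\qquad\text{and}\qquad Z-N\ge cs^{-3},
\end{equation}
since then \(\Phi\ge0\) and \(|\mu|=M+b\le C(Z-N)_+^2+b\). Put
\[
\lambda=\frac\varepsilon2s^{-4},\qquad\Omega=\{v_s<2\lambda\},\qquad G=v_s-\rho*(\kappa_{3s}-\kappa_s).
\]
The function \(G\) is continuous and tends to \(h\) at infinity. Lemmas~\ref{lem:reg} and~\ref{lem:tunnel} apply at every point of \(\overline\Omega\). By \eqref{eq:tunnel} and \eqref{eq:mean},
\[
-\Delta G=4\pi\bigl(\nu*\eta_s-2\rho*\eta_s+\rho*\eta_{3s}\bigr)\ge0
\quad\text{and}\quad v\ge v_s-\rho*\kappa_s\ge G\qquad\text{in }\Omega .
\]
On \(\partial\Omega\) we have \(v_s=2\lambda\), so \eqref{eq:reg} gives \(G\ge\lambda\) there. The minimum principle yields \(v\ge G\ge\min\{\lambda,h\}\) in \(\Omega\).

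Now let \(x\notin\Omega\). The function \(t\mapsto t^4v_t(x)\) is continuous and vanishes as \(t\downarrow0\), so it equals \(\varepsilon\) for some \(t\le s\). Lemma~\ref{lem:reg} at the scale \(t\) gives
\[
v(x)\ge v_t(x)-\rho*\kappa_t(x)\ge\frac\varepsilon2t^{-4}\ge\lambda .
\]
Thus \(v\ge\min\{\lambda,h\}\) everywhere. Since \(\inf v=0\), we conclude that \(h=0\).

It follows that \(v=\Phi\) and that \(\Omega\) contains the complement of a ball. Also \(\Omega\ne\R^3\), for otherwise integrating the first inequality in \eqref{eq:tunnel} would give \(2N\le N\). Choose \(x_0\in\partial\Omega\). We have \(|\nabla\eta_s|\le Cs^{-4}\) and \(|\nabla(\kappa_{3s}-\kappa_s)|\le Cs^{-2}\). So \eqref{eq:reg} at \(x_0\) implies \(|\nabla G|\le C\lambda/s\) on \(B(x_0,s)\). As \(G(x_0)\ge\lambda\), there is a constant \(c_1>0\) such that \(G\ge\lambda/2\) on \(\overline{B(x_0,c_1s)}\). A second use of the minimum principle gives
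\[
\Phi(x)\ge G(x)\ge\frac{c_1\lambda s}{2|x-x_0|}\qquad\text{in }\Omega\setminus B(x_0,c_1s).
\]
By Newton's theorem, \(R\) times the mean of \(\Phi\) over \(\partial B(x_0,R)\) tends to \(Z-N\) as \(R\to\infty\). Hence \(Z-N\ge c_1\lambda s/2\), which proves \eqref{eq:goal}.
\end{proof}

\section{Upper Bounds and Screening}\label{sec:upper}

In this section and the next we assume \(N\ge Z\). Theorem~\ref{thm:lower} then gives \(h+|\mu|\le C\). Away from the nuclei \(\Delta v=4\pi\rho\). Testing this with a smooth cutoff shows that
\begin{equation}\label{eq:massfromv}
\rho(B(x,t))\le Ct\sup_{B(x,2t)}v\qquad\text{if }\delta(x)>2t .
\end{equation}
Where \(v\) is large, \eqref{eq:massfromv} allows fewer electrons than there are available levels. This is the source of the following bound of Keller--Osserman type.

\begin{proposition}\label{prop:upper}
Away from the nuclei, \(v\le C\bigl(1+\delta^{-4}+k^{2/3}\delta^{-2}\bigr)\).
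\end{proposition}

\begin{proof}
Fix \(x\) with \(\delta(x)>0\) and \(v(x)>0\), and let \(R=\delta(x)/2\). Let \(y\) maximize \((R-|y-x|)^4v(y)\) over \(\overline{B(x,R)}\). With \(t=(R-|y-x|)/2\) and \(L=v(y)\), we have
\[
R^4v(x)\le16t^4L,\qquad v\le16L\ \text{ on }B(y,t),\qquad\rho(B(y,t/2))\le CtL,
\]
the last by \eqref{eq:massfromv}. It is enough to show
\begin{equation}\label{eq:tL}
t^4L\le C\bigl(1+R^4+k^{2/3}R^2\bigr).
\end{equation}
This is clear if \(L\le C_2(1+t^{-2})\), so we assume the opposite for a large constant \(C_2\).

Take a partition \(f,g\), radial about \(y\), with \(g=1\) on \(B(y,t/4)\), \(g=0\) outside \(B(y,t/2)\), and gradients bounded by \(C/t\). Let \(Q=\mathbf 1(-\Delta\le L/2)\). The operator \(gQg\) has density \(ng^2\), where \(n=q(L/2)^{3/2}/(6\pi^2)\). Its kinetic energy is at most \(n\int(Lg^2/2+|\nabla g|^2)\). Since \(v\) is subharmonic on \(B(y,t)\) and \(g\) is radial, \(\int vg^2\ge L\int g^2\). Therefore
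\[
\Tr(-\Delta-\Phi-\mu)gQg\le n\Bigl(-\frac L2+h+|\mu|+Ct^{-2}\Bigr)\int g^2\le-ct^3L^{5/2}.
\]
Let \(Q'\le Q\) be the orthogonal projection onto the range of \(Qg\Pi\), and put \(\omega=g(Q-Q')g\). Then \(\omega\in\mathcal P\), \(\omega\le g^2\) and \(\omega\Pi=0\). As \(Q'\) has rank at most \(k\) and \(\Phi+\mu\le v\),
\[
\Tr(-\Delta-\Phi-\mu)\omega\le-ct^3L^{5/2}+16Lk .
\]
By \eqref{eq:I}, the left side is at least \(-CL\rho(B(y,t/2))\ge-CtL^2\). Hence \(t^3L^{3/2}\le C(tL+k)\). So either \(t^4L\le C\) or \(t^2L\le Ck^{2/3}\), and \eqref{eq:tL} follows.
\end{proof}

As a consequence, the nuclei and the nearby electrons attract no more strongly than \(K\) point charges whose size does not depend on \(Z\).

\begin{corollary}\label{cor:screen}
Let \(r=(1+k)^{1/3}\). Then
\begin{gather}
m_r\le m_{6r}+CKr,\qquad N-Z\le m_r+CKr,\label{eq:shell}\\
\Phi_{2r}(x)\le CrW(x)\qquad\text{if }\delta(x)\ge3r .\label{eq:screen}
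\end{gather}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:upper}, \(v\) and \(|\Phi|\) are at most \(C\) on \(\{\delta\ge r/2\}\). The set \(\{r<\delta\le6r\}\) can be covered by \(CK\) balls of radius \(r/4\) centered in it. So \eqref{eq:massfromv} gives the first bound.

Mollify the indicator of \(\{\delta<3r/2\}\) to get \(\xi\in C_c^\infty(\R^3;[0,1])\) with \(\xi=1\) on \(\{\delta\le r\}\), \(\xi=0\) on \(\{\delta\ge2r\}\), and \(r|\nabla\xi|+r^2|\Delta\xi|\le C\). Then
\[
\int\xi\rho-Z=\frac1{4\pi}\int\Phi\Delta\xi\le CKr,
\]
which gives the second bound.

For \(\delta(x)\ge3r\), use the test function \(\psi(y)=\xi(y)/|x-y|\) instead. Its Laplacian is supported in \(\{r\le\delta\le2r\}\). On \(B(R_j,2r)\) we have \(|x-y|\ge|x-R_j|/3\ge r\), and so \(|\Delta\psi|\le Cr^{-2}|x-R_j|^{-1}\). Hence
\[
\Phi_{2r}(x)\le\int\psi\,d\nu-\int\psi\rho=-\frac1{4\pi}\int\Phi\Delta\psi\le CrW(x).\qedhere
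\]
\end{proof}

\section{Exterior \texorpdfstring{\(L^1\)}{L1}-Estimates}\label{sec:exterior}

It remains to bound \(m_{6r}\). We treat minimizers and Hartree--Fock solutions separately. In both cases the linear dependence on \(K\) comes from the Cauchy--Schwarz inequality in the form
\begin{equation}\label{eq:CS}
\iint\sum_{j=1}^Kw_j(x)w_j(y)\varrho(x)\varrho(y)\,dx\,dy\ge\frac1K\Bigl(\int\varrho\Bigr)^2\qquad(0\le\varrho\in L^1).
\end{equation}

\subsection{A family of cuts adapted to the nuclei}

Averaging over half-spaces was introduced in~\cite{FKN,FNV}. It was combined with a folding map for two nuclei in~\cite{CW}, and with one map for each nucleus in~\cite{Wu}. We replace these maps by a single one, which is Lipschitz into \(\ell^1\) with a constant independent of \(K\).

\begin{lemma}\label{lem:cuts}
There are a measure \(\sigma\) and a measurable family of partitions \((f_A,g_A)\) with \(g_A=0\) on \(\{\delta\le3\}\) and \(|\nabla f_A|+|\nabla g_A|\le C\), such that
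\begin{equation}\label{eq:cut1}
\int g_A(x)^2\,d\sigma(A)\le\frac C{W(x)},\qquad\sigma\{A:0<g_A(x)<1\}\le C\qquad(\delta(x)>3).
\end{equation}
Moreover, \(J(x,y)=\int\bigl(g_A(x)^2f_A(y)^2+f_A(x)^2g_A(y)^2\bigr)\,d\sigma(A)\) satisfies
\begin{align}
J(x,y)&\le C(1+|x-y|)&&\text{for all }x,y,\label{eq:cut2}\\
J(x,y)&\ge c|x-y|\sum_jw_j(x)w_j(y)&&\text{if }\delta(x),\delta(y)>6 .\label{eq:cut3}
\end{align}
\end{lemma}

\begin{proof}
Equip \((\R^3)^K\) with the norm \(\|(z_j)\|=\sum_j|z_j|\). With \(\beta=\min\{1,(\delta-4)_+\}\), define
\[
I(x)=\Bigl(\frac{x-R_j}{|x-R_j|^2}\Bigr)_{j=1}^K,\qquad F(x)=\beta(x)\frac{I(x)}{W(x)^2},
\]
where \(F=0\) on \(\{\delta\le4\}\). Then \(\|I\|=W\) and \(\|F\|=\beta/W\). Recall that \(|\nabla W|\le W^2\), and that \(1/W\le5\) where \(\nabla\beta\ne0\). Differentiating the components, we get
\begin{equation}\label{eq:Lip}
|DF_j|\le w_j^2+2w_j+5w_j\le8w_j,\qquad\text{hence}\qquad\|F(x)-F(y)\|\le8|x-y| .
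\end{equation}

For a lower bound let \(\delta(x),\delta(y)\ge5\), say with \(W(x)\le W(y)\). Put \(d=\|F(x)-F(y)\|\). The triangle inequality gives \(1/W(x)-1/W(y)\le d\). From
\[
I(x)-I(y)=W(x)^2\bigl(F(x)-F(y)\bigr)+\bigl(W(x)^2-W(y)^2\bigr)F(y)
\]
we obtain
\[
\|I(x)-I(y)\|\le W(x)^2d+2\bigl(W(y)-W(x)\bigr)\le3W(x)W(y)d .
\]
On the other hand \(|I_j(x)-I_j(y)|=|x-y|/(|x-R_j||y-R_j|)\), as for any inversion. Thus
\begin{equation}\label{eq:embed}
\|F(x)-F(y)\|\ge\frac13|x-y|\sum_jw_j(x)w_j(y)\qquad(\delta(x),\delta(y)\ge5).
\end{equation}

Let \(A\) run through the sets \(\{x:n\cdot F_j(x)>l\}\), indexed by \(j\in\{1,\dots,K\}\), \(n\in\mathbb S^2\) and \(l>0\). Let \(\sigma\) be counting measure in \(j\) times \(\pi^{-1}dS(n)\,dl\). We use \(\int_{\mathbb S^2}(n\cdot z)_+\,dS=\pi|z|\), the symmetry \(n\mapsto-n\), and the identity \(|s_+-t_+|+|s_--t_-|=|s-t|\). They give
\begin{equation}\label{eq:crofton}
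\int\mathbf 1_A(x)\,d\sigma=\|F(x)\|,\qquad\int|\mathbf 1_A(x)-\mathbf 1_A(y)|\,d\sigma=\|F(x)-F(y)\| .
\end{equation}
Fix a real radial \(\varphi\in C_c^\infty(B(0,1))\) with \(\int\varphi^2=1\), and set
\[
g_A(x)=\|\varphi(x-\cdot)\|_{L^2(A)},\qquad f_A(x)=\|\varphi(x-\cdot)\|_{L^2(\R^3\setminus A)} .
\]
This is a partition, with Lipschitz constants at most \(\|\nabla\varphi\|_2\). Since \(A\subset\{\delta>4\}\), we have \(g_A=0\) on \(\{\delta\le3\}\).

If \(\delta(x)>3\), then \(W\) and each \(w_j\) vary by at most a constant factor on \(B(x,1)\). The first bound in \eqref{eq:cut1} thus follows from \eqref{eq:crofton}. If \(0<g_A(x)<1\), then \(l\) lies between the extreme values of \(n\cdot F_j\) on \(\overline{B(x,1)}\). By \eqref{eq:Lip} this interval has length at most \(Cw_j(x)\), and summing over \(j\) proves the second bound. Finally, \eqref{eq:crofton} gives
\[
J(x,y)=\iint\|F(x-z)-F(y-z')\|\,\varphi(z)^2\varphi(z')^2\,dz\,dz' .
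\]
So \eqref{eq:cut2} follows from \eqref{eq:Lip}. For \eqref{eq:cut3} use \eqref{eq:embed}, the slow variation of \(w_j\), and Jensen's inequality
\[
\iint|x-y-z+z'|\,\varphi(z)^2\varphi(z')^2\,dz\,dz'\ge|x-y| .\qedhere
\]
\end{proof}

\subsection{Minimizers}

\begin{proposition}\label{prop:extmin}
A minimizer with \(N\ge Z\) satisfies \(m_6\le CK\).
\end{proposition}

\begin{proof}
Let \(\E_0\) be the functional with \(V=0\). We begin with the usual binding inequality
\begin{equation}\label{eq:binding}
E_V(N)\le\E_V(\gamma_1)+\E_0(\gamma_2)\qquad(\gamma_i\in\mathcal P,\ \Tr\gamma_1+\Tr\gamma_2=N).
\end{equation}
To prove it, let \(\chi_R=\min\{1,(2-|x|/R)_+\}\) and \(\gamma_{i,R}=\chi_R\gamma_i\chi_R\). The missing trace \(n_R\) tends to zero as \(R\to\infty\). Fix a normalized \(\psi\in C_c^\infty\). Add to \(\gamma_{1,R}\) translates of \(\gamma_{2,R}\) and of \(n_R|\psi\rangle\langle\psi|\), so that the three supports are disjoint. The sum is admissible, and its \(p\)-th power is the sum of the \(p\)-th powers. Moving the pieces apart gives
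\[
E_V(N)\le\E_V(\gamma_{1,R})+\E_0(\gamma_{2,R})+Cn_R .
\]
By \eqref{eq:Xpos} and \eqref{eq:Hansen}, \(X(\gamma_{i,R}^p)\ge X(\chi_R\gamma_i^p\chi_R)\to X(\gamma_i^p)\). All other terms converge, and \eqref{eq:binding} follows.

Apply \eqref{eq:binding} to \(\gamma_1=f\gamma f\) and \(\gamma_2=g\gamma g\), where \((f,g)=(f_A,g_A)\). The kinetic terms are compared by \eqref{eq:IMS}. By \eqref{eq:Xpos} and \eqref{eq:Hansen},
\[
X(\gamma^p)-X(\gamma_1^p)-X(\gamma_2^p)\le\iint g(x)^2f(y)^2\frac{|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy .
\]
The quantity \(e(f^2\rho)+e(g^2\rho)-e(\rho)\) vanishes where \(g\in\{0,1\}\), and is at most \(\Lambda(\rho+\rho^{4/3})\) elsewhere. Since \(f=1\) on \(\{\delta\le2\}\), we arrive at
\begin{equation}\label{eq:cutineq}
\begin{split}
\iint_{\{\delta(y)>2\}}&g(x)^2f(y)^2\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy
\le\int\Phi_2g^2\rho+C\int_{\{0<g<1\}}(\rho+\rho^{4/3})\\
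&+\iint g(x)^2f(y)^2\frac{|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy .
\end{split}
\end{equation}
By \eqref{eq:screen} with \(r=1\), we may replace \(\Phi_2\) by \(CW\). All terms are then nonnegative, and we integrate with respect to \(\sigma\).

On the left, restrict to \(\delta(x),\delta(y)>6\) and symmetrize. By \eqref{eq:cut3} and \eqref{eq:CS}, the result is at least \(cm_6^2/K\). On the right use \eqref{eq:cut1}, \eqref{eq:cut2} and \(\int|\gamma^p(x,y)|^2dy\le\rho(x)\). This yields
\[
\frac{m_6^2}K\le C\int_{\{\delta>3\}}(\rho+\rho^{4/3})+C\iint_{\{\delta(x)>3\}}\frac{|\gamma^p(x,y)|^2}{|x-y|}\,dx\,dy .
\]
Let \(\chi=\min\{1,(\delta-2)_+\}\). Since \(\Phi\le C\) on its support, \eqref{eq:R} gives \(T(\chi)\le Cm_2\). By \eqref{eq:xc}, the right side above is therefore at most \(Cm_2\). With \eqref{eq:shell} we get \(m_6^2\le CK(m_6+K)\), and so \(m_6\le CK\).
\end{proof}

\subsection{Hartree--Fock solutions}

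For a solution that is not a minimizer, \eqref{eq:binding} is of no use. However, the pair density
\[
\rho_2(x,y)=\rho(x)\rho(y)-|\gamma(x,y)|^2
\]
is nonnegative. This lets us run Lieb's argument~\cite{Lieb1984} in the exterior region.

\begin{proposition}\label{prop:exthf}
Let \(\gamma\) be a Hartree--Fock solution with \(k<\infty\) holes and \(N\ge Z\), and let \(r=(1+k)^{1/3}\). Then \(m_{4r}\le CKr\).
\end{proposition}

\begin{proof}
For \(\alpha>0\) put
\[
\beta=\min\{1,(\delta/r-3)_+\},\qquad\chi=\frac\beta{\sqrt{W+\alpha}},\qquad u=\frac{\sqrt\rho}{W+\alpha},\qquad m=\int\beta^2\rho .
\]
By \eqref{eq:T} and \(\tau\ge|\nabla\sqrt\rho|^2\),
\begin{align*}
T(\chi)-\int|\nabla\chi|^2\rho&\ge\int\nabla\bigl((W+\alpha)u\bigr)\cdot\nabla(\beta^2u)\\
&=\int(W+\alpha)\bigl(|\nabla(\beta u)|^2-u^2|\nabla\beta|^2\bigr)\\
&\qquad+\int u^2\beta\nabla\beta\cdot\nabla W+\frac12\int\nabla W\cdot\nabla(\beta^2u^2).
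\end{align*}
The last integral vanishes. Indeed, \(\beta^2u^2\) and its gradient are integrable, and on their support \(W\) is harmonic with bounded gradient. Where \(\nabla\beta\ne0\) we have \(|\nabla\beta|\le1/r\), \((W+\alpha)u^2\le4r\rho\) and \(u^2|\nabla W|\le\rho\). By \eqref{eq:shell}, it follows that
\[
T(\chi)-\int|\nabla\chi|^2\rho\ge-\frac5r(m_{3r}-m_{4r})\ge-CK .
\]
Insert this in \eqref{eq:HFid} and use \(\mu_i\le\mu\le0\). We obtain
\[
\begin{split}
\iint_{\{\delta(y)>2r\}}\frac{\chi(x)^2\rho_2(x,y)}{|x-y|}\,dx\,dy\le{}&CK+\int\Phi_{2r}\chi^2\rho\\
&+\iint_{\{\delta(y)\le2r\}}\frac{\chi(x)^2|\gamma(x,y)|^2}{|x-y|}\,dx\,dy .
\end{split}
\]
In the last integral \(|x-y|^{-1}\le3/\delta(x)\le3W(x)\). By \eqref{eq:screen}, the right side is thus at most \(CK+Crm\). On the left we insert the factor \(\beta(y)^2\le1\), let \(\alpha\downarrow0\), and symmetrize:
\[
\frac12\iint\beta(x)^2\beta(y)^2\,\frac{W(x)^{-1}+W(y)^{-1}}{|x-y|}\,\rho_2(x,y)\,dx\,dy\le CK+Crm .
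\]
Since \(|x-R_j|+|y-R_j|\ge|x-y|\), the quotient is at least \(\sum_jw_j(x)w_j(y)\). This sum is at most \(1\). So \eqref{eq:CS} and \(\int|\gamma(x,y)|^2dy=\rho(x)\) give
\[
\frac{m^2}K-m\le CK+Crm .
\]
Hence \(m_{4r}\le m\le CKr\).
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \(N\ge Z\). By \eqref{eq:shell} with \(r=1\) and Proposition~\ref{prop:extmin},
\[
N-Z\le m_6+CK\le CK .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hf}]
If \(N\ge Z\), then \eqref{eq:shell} and Proposition~\ref{prop:exthf} give \(N-Z\le m_{6r}+CKr\le CKr\), with \(r=(1+k)^{1/3}\).

The comparison with the Morse index is classical~\cite{Lions,BLLS}, and we recall it. Let \(\gamma'=\gamma-|u_N\rangle\langle u_N|\). Then \(H_{\gamma'}\le H_\gamma\) and \(H_{\gamma'}u_N=\mu_Nu_N\). For normalized \(u\in H^1\) with \(\gamma'u=0\),
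\begin{equation}\label{eq:koopmans}
\E_V(\gamma'+|u\rangle\langle u|)=\E_V(\gamma')+\langle u,H_{\gamma'}u\rangle .
\end{equation}
Let \(\psi\) be a unit vector in the range of \((1-\gamma)\mathbf 1(H_\gamma<\mu_N)\). Replacing \(u_N\) by \(u_N\cos t+\psi\sin t\) changes the energy by
\[
\sin^2t\,\langle\psi,(H_{\gamma'}-\mu_N)\psi\rangle\le\sin^2t\,\langle\psi,(H_\gamma-\mu_N)\psi\rangle .
\]
The last expectation is negative. So the second variation is negative definite on these directions, and the Morse index is at least the number of holes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
The bounds \eqref{eq:thm-pot} are Theorem~\ref{thm:lower} and Proposition~\ref{prop:upper} with \(k=0\). For \(0<t\le1\), cover \(\{t<\delta\le2t\}\) by \(CK\) balls of radius \(t/4\) centered in it. By \eqref{eq:massfromv} and Proposition~\ref{prop:upper}, \(m_t-m_{2t}\le CKt^{-3}\). Also \(m_1\le CK\), by \eqref{eq:shell} and Proposition~\ref{prop:extmin} or~\ref{prop:exthf}. Summing over \(t=2^ir\le1\) proves \eqref{eq:thm-size}.

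For integer \(N\), a Hartree--Fock minimizer is a projection~\cite{Lieb1981,Bach} and solves the Hartree--Fock equations~\cite{LS}. It has no holes, by Theorem~\ref{thm:hf}. Taking \(u=u_N\) in \eqref{eq:koopmans} gives
\[
E_V(N-1)\le\E_V(\gamma')=E_V(N)-\mu_N .
\]
Theorem~\ref{thm:lower} with \(\mu=\mu_N\) now yields \eqref{eq:thm-ion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} A.~Anantharaman and E.~Canc\`es, \emph{Existence of minimizers for Kohn--Sham models in quantum chemistry}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 2425--2455.

\bibitem{Bach} V.~Bach, \emph{Error bound for the Hartree--Fock energy of atoms and molecules}, Comm. Math. Phys. \textbf{147} (1992), 527--548.

\bibitem{BLLS} V.~Bach, E.~H. Lieb, M.~Loss, and J.~P. Solovej, \emph{There are no unfilled shells in unrestricted Hartree--Fock theory}, Phys. Rev. Lett. \textbf{72} (1994), 2981--2983.

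\bibitem{BL} R.~Benguria and E.~H. Lieb, \emph{The most negative ion in the Thomas--Fermi--von Weizs\"acker theory of atoms and molecules}, J. Phys. B \textbf{18} (1985), 1045--1059.

\bibitem{CW} L.~Chen and Y.~Wu, \emph{Asymptotic neutrality for the ionization conjecture in the two-center Thomas--Fermi--Dirac--von Weizs\"acker theory}, arXiv:2610.09997 (2026). Also listed under the title \emph{A complete resolution of the ionization conjecture in molecular Thomas--Fermi--Dirac--von Weizs\"acker theory}.

\bibitem{FdlL} C.~Fefferman and R.~de~la Llave, \emph{Relativistic stability of matter. I}, Rev. Mat. Iberoamericana \textbf{2} (1986), 119--213.

\bibitem{FS} C.~Fefferman and L.~A. Seco, \emph{Asymptotic neutrality of large ions}, Comm. Math. Phys. \textbf{128} (1990), 109--130.

\bibitem{FKN} R.~L. Frank, R.~Killip, and P.~T. Nam, \emph{Nonexistence of large nuclei in the liquid drop model}, Lett. Math. Phys. \textbf{106} (2016), 1033--1036.

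\bibitem{FLSS} R.~L. Frank, E.~H. Lieb, R.~Seiringer, and H.~Siedentop, \emph{M\"uller's exchange-correlation energy in density-matrix-functional theory}, Phys. Rev. A \textbf{76} (2007), 052517.

\bibitem{FNV} R.~L. Frank, P.~T. Nam, and H.~Van Den Bosch, \emph{The ionization conjecture in Thomas--Fermi--Dirac--von Weizs\"acker theory}, Comm. Pure Appl. Math. \textbf{71} (2018), 577--614.

\bibitem{FNVMuller} R.~L. Frank, P.~T. Nam, and H.~Van Den Bosch, \emph{The maximal excess charge in M\"uller density-matrix-functional theory}, Ann. Henri Poincar\'e \textbf{19} (2018), 2839--2867.

\bibitem{Goto2020} Y.~Goto, \emph{The maximal excess charge in reduced Hartree--Fock molecule}, arXiv:2002.11864 (2020).

\bibitem{Goto2021} Y.~Goto, \emph{The maximal negative ion of molecules in Schr\"odinger, Hartree--Fock, and M\"uller theories}, arXiv:2107.01826 (2021).

\bibitem{Hansen} F.~Hansen, \emph{An operator inequality}, Math. Ann. \textbf{246} (1980), 249--250.

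\bibitem{Kehle} C.~Kehle, \emph{The maximal excess charge for a family of density-matrix-functional theories including Hartree--Fock and M\"uller theories}, J. Math. Phys. \textbf{58} (2017), 011901.

\bibitem{LL} E.~Lenzmann and M.~Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE \textbf{6} (2013), 1183--1211.

\bibitem{Lewin} M.~Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. \textbf{260} (2011), 3535--3595.

\bibitem{Lieb1981} E.~H. Lieb, \emph{Variational principle for many-fermion systems}, Phys. Rev. Lett. \textbf{46} (1981), 457--459.

\bibitem{Lieb1984} E.~H. Lieb, \emph{Bound on the maximum negative ionization of atoms and molecules}, Phys. Rev. A \textbf{29} (1984), 3018--3028.

\bibitem{LSST} E.~H. Lieb, I.~M. Sigal, B.~Simon, and W.~Thirring, \emph{Approximate neutrality of large-\(Z\) ions}, Comm. Math. Phys. \textbf{116} (1988), 635--644.

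\bibitem{LS} E.~H. Lieb and B.~Simon, \emph{The Hartree--Fock theory for Coulomb systems}, Comm. Math. Phys. \textbf{53} (1977), 185--194.

\bibitem{LT} E.~H. Lieb and W.~Thirring, \emph{Bound for the kinetic energy of fermions which proves the stability of matter}, Phys. Rev. Lett. \textbf{35} (1975), 687--689.

\bibitem{Lions} P.-L. Lions, \emph{Solutions of Hartree--Fock equations for Coulomb systems}, Comm. Math. Phys. \textbf{109} (1987), 33--97.

\bibitem{Nam} P.~T. Nam, \emph{The ionization problem in quantum mechanics}, arXiv:2206.15393 (2022).

\bibitem{OpenAI} OpenAI, \emph{Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{SSS} L.~A. Seco, I.~M. Sigal, and J.~P. Solovej, \emph{Bound on the ionization energy of large atoms}, Comm. Math. Phys. \textbf{131} (1990), 307--315.

\bibitem{Solovej1991} J.~P. Solovej, \emph{Proof of the ionization conjecture in a reduced Hartree--Fock model}, Invent. Math. \textbf{104} (1991), 291--311.

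\bibitem{Solovej2003} J.~P. Solovej, \emph{The ionization conjecture in Hartree--Fock theory}, Ann. of Math. (2) \textbf{158} (2003), 509--576.

\bibitem{Wu} S.~Wu, \emph{Uniform ionization bounds in molecular Thomas--Fermi--Dirac--von Weizs\"acker theory}, arXiv:2611.30418 (2026).

\end{thebibliography}

\end{document}
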